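\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\disc}{\operatorname{disc}}

\title[The frequency of high rank]{The frequency of high rank among elliptic K3 surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the rank zero curves in a family have Tate--Shafarevich groups of typical size $S$. Sarnak's Conjecture and the heuristics of Watkins and of Park, Poonen, Voight and Wood predict that a proportion $S^{-(r-1)/2+o(1)}$ of the family has rank at least $r$. We prove this prediction for $r=2$ in the family of all elliptic curves of height two over $\F_p(t)$, where $S\approx p$ and $p\to\infty$. We also prove the predicted lower bound for every $r\le 16$. In particular the average rank is $\frac12+O(p^{-1/2})$, and curves of high rank are far more numerous than any fixed algebraic construction accounts for. The proofs use the theorem of Bergeron, Li, Millson and M\oe glin on special cycles, and Taelman's description of ordinary K3 surfaces.
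\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $E$ be an elliptic curve over $\Q$, and let $E_d$ be its quadratic twist by a squarefree integer $d$. Goldfeld \cite{Go} conjectured that the rank of $E_d$ has mean $\frac12$, and Fiorilli \cite{Fi} deduced this from the Riemann Hypothesis together with a hypothesis on the nonreal zeros of $L(E_d,s)$. Smith \cite{Sm} has since shown that almost all $E_d$ have $2^\infty$-Selmer corank at most one, and proofs of the analytic conjecture have been announced in \cite{OA1,OA2}.

The finer question raised in \cite{Fi} is how many exceptions there are. Sarnak's Conjecture, refined in \cite{CKRS}, states that about $D^{3/4}$ of the twists with $|d|\le D$ have even rank at least two. Fiorilli obtained the upper bound $D^{3/4+\epsilon}$ from a Montgomery-type hypothesis. To our knowledge no power saving over the trivial bound is known unconditionally, and the exponent $\frac12$ in the lower bound of Gouv\^ea and Mazur \cite{GM} has not been improved.

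The exponent $\frac34$ comes from a discretization heuristic. The normalized central value is the square of an integer of size about $S^{1/2}$, where $S$ is the typical order of the Tate--Shafarevich group in rank zero. This integer should vanish with probability about $S^{-1/2}$. Watkins \cite{Wa} applied the argument to the family of all elliptic curves. Park, Poonen, Voight and Wood \cite{PPVW} extended it to the prediction
\begin{equation}\label{eq:heuristic}
\operatorname{Prob}(\text{rank}\ge r)=S^{-\frac{r-1}2+o(1)},
\end{equation}
on which their heuristic for the boundedness of ranks rests.

We are not able to prove \eqref{eq:heuristic} over $\Q$. The purpose of this paper is to study it in the family of all elliptic curves of a given height $n$ over $\F_p(t)$, as $p\to\infty$. Here $S\approx p^{n-1}$, so the first case in which \eqref{eq:heuristic} has content is $n=2$. This is the case that we treat.

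\subsection{Curves of rank at least two}

For a prime $p\ge5$, let $\mathcal E(p)$ be the set of elliptic curves
\begin{equation}\label{eq:weierstrass}
E:\ y^2=x^3+A(t)x+B(t),
\end{equation}
where $A$ and $B$ are binary forms over $\F_p$ of degrees $8$ and $12$, and there is no point of $\mathbb P^1$ at which they vanish to orders at least $4$ and $6$ respectively. We count equations, so that $\#\mathcal E(p)=p^{22}+O(p^{21})$. The minimal regular model of \eqref{eq:weierstrass} is a K3 surface. By \cite{ASD}, the rank $r(E)$ of $E(\F_p(t))$ equals the analytic rank. Put
$$P_r(p):=\frac{\#\{E\in\mathcal E(p): r(E)\ge r\}}{\#\mathcal E(p)}.$$
Monodromy arguments and the large sieve bound $P_2(p)$ by a small negative power of $p$; see Feng, Landesman and Rains \cite{FLR}, and Kowalski \cite{Ko} for quadratic twists. Our first result determines the exponent.

\begin{theorem}\label{thm:two}
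For every $\epsilon>0$ and all sufficiently large primes $p$,
$$p^{-\frac12-\epsilon}\ll_\epsilon P_2(p)\ll p^{-\frac12}.$$
\end{theorem}

\begin{corollary}\label{cor:average}
Each of the ranks $0$ and $1$ occurs for a proportion $\frac12+O(p^{-1/2})$ of $\mathcal E(p)$, and the exponent $\frac12$ cannot be increased in both of these estimates. Moreover
$$\frac1{\#\mathcal E(p)}\sum_{E\in\mathcal E(p)}r(E)=\frac12+O(p^{-\frac12}).$$
\end{corollary}

Costa and Tschinkel \cite{CT} observed numerically that unforced jumps in the Picard rank of the reductions of a K3 surface over $\Q$ occur with frequency about $p^{-1/2}$. Theorem \ref{thm:two} gives a law of this Lang--Trotter type on average.

\begin{corollary}\label{cor:LT}
Let $H\ge x$, with $x$ large. Let $(A,B)$ run over the pairs of integral binary forms of degrees $8$ and $12$ with coefficients in $[-H,H]$. The number of primes $p\le x$ for which the reduction of \eqref{eq:weierstrass} lies in $\mathcal E(p)$ and has rank at least two is on average $\gg_\epsilon x^{1/2-\epsilon}$ and $\ll x^{1/2}/\log x$.
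\end{corollary}

\begin{remark}
The closest earlier theorem known to us is due to Achter and Howe \cite{AH}. They show that a proportion $q^{-1/2+o(1)}$ of the principally polarized abelian surfaces over $\F_q$ are split. Their argument goes through products of elliptic curves, which are not available in our $18$-dimensional moduli space.
\end{remark}

\begin{remark}
A curve of rank at least two lies on a Noether--Lefschetz divisor of discriminant $2h\ll p^{1/2}$. The upper bound therefore follows if each of these divisors has the expected number of points. The general bound for their Betti numbers is $O(h^9)$, which is far too large for the Lang--Weil estimate. We show that the cohomology is small in degrees up to $8$, and this is exactly enough to reach $h\asymp p^{1/2}$. This step uses \cite{BLMM}, which relies on Arthur's endoscopic classification. The lower bounds do not use it.
\end{remark}

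\subsection{Curves of higher rank}

Our second result gives the lower bound in \eqref{eq:heuristic} for larger $r$.

\begin{theorem}\label{thm:high}
Fix $2\le r\le16$ and $\epsilon>0$. For all sufficiently large primes $p$, the proportion of $E\in\mathcal E(p)$ having rank exactly $r$ and trivial Tate--Shafarevich group is
$$\gg_\epsilon p^{-\frac{r-1}2-\epsilon}.$$
In the other direction, $P_r(p)\ll p^{-1+1/r}$.
\end{theorem}

\begin{remark}
The analogue of the Gouv\^ea--Mazur construction is to impose $r-1$ independent points of bounded height, and to gain one more from the root number. This gives a proportion of order $p^{-(r-1)}$, the square of the proportion in Theorem \ref{thm:high}. The additional curves come from K3 surfaces whose Picard lattice has discriminant of size $p$. Such a surface carries about $p^{(r-1)/2}$ inequivalent elliptic fibrations.
\end{remark}

\begin{remark}
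For $r\ge3$ our two bounds do not match. We prove nothing about heights greater than two, where the moduli spaces are no longer Shimura varieties. The constants in the lower bounds are ineffective, because we use the Brauer--Siegel Theorem.
\end{remark}

\section{Preliminaries on K3 surfaces and lattices}

By an \emph{elliptic K3 surface} we mean a K3 surface $X$ over $\F_p$ with a genus one fibration and a section. Isomorphisms must respect the fibration and the section, but may act on the base. The classes $e$ of a fibre and $\sigma$ of the section span a hyperbolic plane $U\subset\Pic X$. Its orthogonal complement $\Lambda(X)$ is even and negative definite. By the Shioda--Tate formula, the rank of $\Lambda(X)$ is at least the rank of the generic fibre, with equality if all geometric fibres are irreducible.

The group $\mathrm{GL}_2(\F_p)\times\F_p^\times$ acts on $\mathcal E(p)$ by $(A,B)\mapsto(u^4A\circ g,\,u^6B\circ g)$, and the pairs $(g,u)=(\lambda,\lambda^{-2})$ act trivially. The orbits of the quotient group are the isomorphism classes of elliptic K3 surfaces, and the stabilizers are their automorphism groups. Hence
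\begin{equation}\label{eq:orbit}
\#\{E\in\mathcal E(p)\text{ with model }X\}=\frac{\#\mathrm{GL}_2(\F_p)}{\#\operatorname{Aut}X}.
\end{equation}

Let $\gamma_1,\dots,\gamma_{22}$ be the eigenvalues of Frobenius on $H^2(X_{\overline\F_p},\Q_\ell(1))$. They have absolute value $1$. The Tate Conjecture holds for $X$ \cite{ASD}, and so does the Artin--Tate formula \cite{Mi}:
\begin{equation}\label{eq:AT}
\#\operatorname{Br}(X)\cdot|\det\Lambda(X)|=p\prod_{\gamma_i\ne1}(1-\gamma_i).
\end{equation}
The group $\operatorname{Br}(X)$ is the Tate--Shafarevich group of the generic fibre.

Let $\LL=U^2\oplus E_8(-1)^2$ be the even unimodular lattice of signature $(2,18)$. We write $\mathrm O^+(\LL)$ for the group of isometries that preserve the orientation of positive planes. The dual of a lattice $T$ is denoted by $T^*$, and a \emph{root} is a vector of square $-2$. We need the following results of Nikulin.

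\begin{lemma}\label{lem:nikulin}
\textup{(a)} Let $T$ be an even lattice of signature $(2,18-r)$, where $r\ge2$, and suppose that $T^*/T$ is cyclic. The even negative definite lattices $\Lambda$ of rank $r$ whose discriminant form is opposite to that of $T$ form a nonempty genus. For each of them, $T\oplus\Lambda$ has an overlattice isometric to $\LL$ in which both summands are primitive.

\textup{(b)} Any two primitive embeddings into $\LL$ of an even negative definite lattice of rank at most $5$ differ by an element of $\mathrm O^+(\LL)$. The orthogonal complement of the image has $U$ as a direct summand.
\end{lemma}

\begin{proof}
Part (a) follows from \cite[Corollaries 1.6.2, 1.9.4 and 1.10.2]{Ni}. Part (b) with $\mathrm O(\LL)$ in place of $\mathrm O^+(\LL)$ follows from \cite[Corollary 1.13.5 and Theorem 1.14.4]{Ni}. The orientation can be corrected by reflecting in a vector of square $2$ of the summand $U$.
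\end{proof}

\begin{lemma}\label{lem:mass}
Fix $r\ge2$ and let $m$ be a large prime. A genus of even negative definite lattices of rank $r$ and determinant $\pm m$ or $\pm2m$ contains $\gg_\epsilon m^{(r-1)/2-\epsilon}$ isometry classes without roots.
\end{lemma}

\begin{proof}
In a fixed rank $n\ge1$ there are $O(1)$ definite genera of determinant $\pm m$, $\pm2m$ or $\pm4m$. By the mass formula \cite{CS}, together with Siegel's Theorem when $n=2$, each has mass $m^{(n-1)/2+o(1)}$. Automorphism groups have bounded order, so the same estimate holds for the class numbers.

If $\rho\in\Lambda$ is a root, then $\Z\rho\oplus\rho^\perp$ has index at most $2$ in $\Lambda$. So $\rho^\perp$ has rank $r-1$ and one of the above determinants, and it determines $\Lambda$ up to $O(1)$ choices. Thus only $O_\epsilon(m^{(r-2)/2+\epsilon})$ classes have a root.
\end{proof}

Fix an embedding $\iota:W(\overline\F_p)\to\C$. We call $\gamma\in\mathrm O(\LL\otimes\Q)$ \emph{admissible} if it satisfies the following conditions.
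\begin{itemize}
\item $\gamma$ is semisimple, its eigenvalues have absolute value $1$, and it preserves $\LL\otimes\Z_\ell$ for all $\ell\ne p$.
\item $\LL\otimes\Z_p=L^{-1}\oplus L^0\oplus L^1$, with summands of ranks $1,18,1$, and $\gamma L^i=p^iL^i$.
\item $(L^{-1}\oplus L^1)\otimes_\iota\C$ is the complexification of a positive definite real plane.
\item No root of $\LL$ is fixed by a positive power of $\gamma$.
\end{itemize}

\begin{lemma}\label{lem:taelman}
Let $p\ge11$. To each admissible $\gamma$ one can attach an elliptic K3 surface $X$ with irreducible geometric fibres, such that $\Lambda(X)\cong\LL^\gamma$, Frobenius acts on $U^\perp$ with the eigenvalues of $\gamma$, and $\#\operatorname{Aut}X\ll1$. The isomorphism class of $X$ determines the $\mathrm O(\LL)$-conjugacy class of $\gamma$.
\end{lemma}

\begin{proof}
Taelman \cite{Ta} attaches to an ordinary K3 surface $X$ over $\F_p$ a triple $(M,F,\mathcal K)$. Here $M$ is the Betti lattice of the canonical lift along $\iota$, $F$ is Frobenius, and $\mathcal K$ is the ample cone. The geometric Picard group consists of the vectors fixed by a power of $F/p$, and $\Pic X=M^{F=p}$. He proves that this functor is fully faithful. He also proves unconditionally that its image contains the triple $(U\oplus\LL,\ p(1\oplus\gamma),\ \mathcal K)$ whenever $\gamma$ satisfies the first three conditions above and $\mathcal K$ is an $F$-stable Weyl chamber containing a lattice vector of square less than $p-4$.

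Take a basis $e,\sigma$ of $U$ with $e^2=0$, $\sigma^2=-2$ and $e\cdot\sigma=1$, and put $a=\sigma+3e$. Then $a^2=4$, and the complement of $a$ in $U$ is $\langle-4\rangle$. By the fourth condition, $a$ is orthogonal to no root of the geometric Picard lattice. It therefore lies in a chamber $\mathcal K$, which is $F$-stable. We obtain a K3 surface $X$ on which $a$ is ample.

The classes $e$ and $\sigma$ are effective and have degree $1$ with respect to $a$, so every divisor in either class is integral. Hence $|e|$ is a genus one fibration with irreducible fibres, and $\sigma$ is a section. The group $\operatorname{Aut}X$ fixes $a$, so it is finite. It embeds in $\mathrm{GL}_{22}(\Z)$, so its order is bounded. The last assertion follows from functoriality.
\end{proof}

\section{Curves of high rank in terms of points on Shimura varieties}

For $h\ge1$, fix a primitive vector $v_h\in\LL$ of square $-2h$. Its orthogonal complement $T_h$ has signature $(2,17)$, and $T_h^*/T_h$ is cyclic of order $2h$. The stabilizer $\Gamma_h$ of $v_h$ in $\mathrm O^+(\LL)$ is the group of orientation-preserving isometries of $T_h$ that act trivially on $T_h^*/T_h$. Let $\mathcal D$ be the associated Hermitian symmetric domain, of dimension $17$, and put
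$$Y_h:=\Gamma_h\backslash\mathcal D.$$
We write $b_j(Y_h)$ for its rational Betti numbers. The next lemma collects what we need from the theory of integral models.

\begin{lemma}\label{lem:model}
Let $p\nmid6h$. There is a quasi-projective variety $\mathcal F_h$ over $\F_p$ with the following properties.

\textup{(a)} For all $j$ and all $\ell\ne p$, we have $\dim H_c^{34-j}(\mathcal F_h\otimes\overline\F_p,\Q_\ell)=b_j(Y_h)$.

\textup{(b)} The number of isomorphism classes of pairs $(X,v)$, where $X$ is an elliptic K3 surface and $v\in\Lambda(X)$ is primitive of square $-2h$, is $\ll\#\mathcal F_h(\F_p)$. The implied constant is absolute.
\end{lemma}

\begin{proof}
Let $\mathsf K\subset\mathrm{SO}(T_h\otimes\widehat\Z)$ be the subgroup acting by $\pm1$ on $T_h^*/T_h$, and let $\mathsf K'$ be the subgroup acting trivially on $T_h^*/3T_h$. Both are hyperspecial at $p$, and $\mathsf K'$ is neat. The Shimura variety of level $\mathsf K'$ has a smooth canonical model $\mathcal S_h$ over $\Z_{(p)}$ \cite{MP2}. Let $\mathcal F_h$ be the quotient of its special fibre by $\mathsf K/\mathsf K'$. Since $T_h$ has $U$ as a summand, strong approximation identifies the corresponding quotient of $\mathcal S_h(\C)$ with $Y_h$.

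The scheme $\mathcal S_h$ is a finite quotient of a $\mathrm{GSpin}$ model. The latter has a smooth proper compactification whose boundary is a relative normal crossings divisor \cite{MP3}. So the two geometric fibres of $\mathcal S_h$ have equivariantly isomorphic compactly supported cohomology. Taking invariants and applying Poincar\'e duality gives (a).

For (b), note that $\xi=\sigma+2e$ is a quasi-polarization of degree $2$, orthogonal to $\sigma$ and $v$. We use the Kuga--Satake period map \cite[Section 5]{MP1}; see also \cite{IIK}. It is an \'etale morphism of Deligne--Mumford stacks of finite type over $\Z[\frac12]$, from the orientation double cover of the moduli stack of such pairs $(X,\xi)$ to the Shimura stack of $\xi^\perp$. It identifies the divisor classes orthogonal to $\xi$ with the special endomorphisms at the period point.

Thus $\sigma$ and $v$ lift the period point to the special cycle attached to $\langle-2\rangle\oplus\langle-2h\rangle$. This lattice is unimodular at $p$, so the cycle is a union of canonical models of smaller Shimura stacks (\cite[Sections 6--7]{MP2}, \cite[Section 4.4]{AGHM}). Since $v$ is primitive in $U^\perp$, the lifted point lies on the stack attached to $T_h$ and its discriminant kernel. Reversing the orientation acts through an element of $\mathsf K$. Hence $(X,v)$ gives a well-defined point of $\mathcal F_h(\F_p)$.

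Conversely, this point determines the period point of $(X,\xi)$ and the two special endomorphisms, up to orientation and automorphisms. The period map for degree $2$ depends on neither $h$ nor $p$. Its fibres, and the automorphism groups on both sides, therefore have bounded size. This bounds both the number of geometric pairs $(X,v)$ over a given point and the number of their forms over $\F_p$.
\end{proof}

\begin{proposition}\label{prop:reduction}
There is an absolute constant $C$ such that, for $r\ge2$ and all large $p$,
$$P_r(p)\ll p^{-18}\sum_{h\le Cp^{1/r}}\#\mathcal F_h(\F_p).$$
\end{proposition}

\begin{proof}
Suppose that $r(E)\ge r$, and let $X$ be the model of $E$. The lattice $\Lambda(X)$ has rank between $r$ and $20$, and $|\det\Lambda(X)|\le2^{22}p$ by \eqref{eq:AT}. By Minkowski's Theorem it contains a primitive vector of square $-2h$ with $h\le Cp^{1/r}$. For large $p$ we have $p\nmid6h$. Now apply Lemma \ref{lem:model}(b), noting that each $X$ accounts for at most $p^4$ equations by \eqref{eq:orbit}.
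\end{proof}

\section{Noether--Lefschetz divisors: an upper bound for $\#\mathcal F_h(\F_p)$}

All implied constants in this section are absolute. We first bound the total Betti number.

\begin{lemma}\label{lem:total}
We have $\sum_jb_j(Y_h)\ll h^9$.
\end{lemma}

\begin{proof}
Consider the divisor in the quotient of the period domain of $\LL$ by $\mathrm O^+(\LL)$ cut out by all vectors of square $-2h$. By Siegel's formula (see \cite{Ku}), its volume is a constant multiple of the $h$-th Fourier coefficient $\sum_{d\mid h}d^9$ of the Eisenstein series of weight $10$. One of its components is birational to $Y_h$, so $\operatorname{vol}(Y_h)\ll h^9$.

The subgroup of $\Gamma_h$ acting trivially on $\LL/3\LL$ is torsion-free and has bounded index. By a theorem of Gromov \cite{BGS}, the total Betti number of a finite volume manifold covered by $\mathcal D$ is at most a constant times its volume. Rational cohomology injects into that of a finite cover, and the lemma follows.
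\end{proof}

To do better in low degree we need a bound for spaces of Siegel modular forms. Let $M_t(h)$ be the space of holomorphic Siegel modular forms of degree $t$ and weight $\frac{19}2$ for the Weil representation attached to $T_h(-1)$. Such a form has one component for each $\mu\in(T_h^*/T_h)^t$.

\begin{lemma}\label{lem:siegel}
For $1\le t\le4$ we have $\dim M_t(h)\ll h^t$.
\end{lemma}

\begin{proof}
A classical theorem of Siegel states that a nonzero scalar form of degree $t$, level one and weight $\kappa>0$ has a nonzero Fourier coefficient whose index has trace $O_t(\kappa)$.

Let $0\ne\phi\in M_t(h)$, and let $\tau$ be the least trace of an index occurring in $\phi$. The kernel of the Weil representation has finite index $N$ in $\mathrm{Mp}_{2t}(\Z)$. Multiply together the $N$ translates of a nonzero component of $\phi$, and square the product. This gives a nonzero scalar form of level one and weight $19N$. Each translate is a linear combination of components of $\phi$, so every index occurring in this form has trace at least $2N\tau$. Hence $\tau\ll1$.

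It follows that a form in $M_t(h)$ is determined by its coefficients of bounded trace. For each $\mu$, the indices are positive semidefinite and lie in a single coset of the lattice of half-integral symmetric matrices. So only $O(1)$ of them have bounded trace. There are $(2h)^t$ values of $\mu$.
\end{proof}

\begin{lemma}\label{lem:low}
For odd $j\le7$ we have $b_j(Y_h)=0$. For $0\le k\le4$ we have $b_{2k}(Y_h)\ll h^k$.
\end{lemma}

\begin{proof}
For a negative definite subspace $W\subset T_h\otimes\Q$ of dimension $t$, let $c(W)\in H^{2t}(Y_h,\Q)$ be the class of the special cycle of periods orthogonal to $W$. Let $\lambda$ be the class of the Hodge bundle. Bergeron, Li, Millson and M\oe glin \cite{BLMM} prove the following for a connected Shimura variety of signature $(2,n)$ and $j<n/2$. If $j$ is odd then $H^j$ vanishes. If $j=2k$ then $H^j$ is spanned by the classes $\lambda^{k-t}c(W)$ with $0\le t\le k$. These statements descend from a neat cover to $Y_h$, for which $n=17$. It therefore suffices to show that, for $1\le t\le4$, the classes $c(W)$ span a space of dimension $O(h^t)$.

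Let $\beta$ be a negative definite $t\times t$ matrix and let $\mu\in(T_h^*/T_h)^t$. Let $Z(\beta,\mu)$ be Kudla's weighted cycle class. It is a sum with positive rational coefficients of the classes $c(\langle x\rangle)$, where $x=(x_1,\dots,x_t)$ runs over the $\Gamma_h$-orbits of tuples in $\mu+T_h^t$ with Gram matrix $\beta$. By the theorem of Kudla and Millson \cite{KM} (see \cite{BR} for this vector-valued form), every linear functional on $H^{2t}(Y_h,\C)$ sends the $Z(\beta,\mu)$ to the nondegenerate Fourier coefficients of an element of $M_t(h)$. By Lemma \ref{lem:siegel}, the $Z(\beta,\mu)$ span a space of dimension $O(h^t)$.

We show that each $c(W)$ lies in this span, by induction on $|\det(W\cap T_h^*)|$. Choose a basis $x$ of $W\cap T_h^*$, with Gram matrix $\beta$ and class $\mu$. Let $x'$ be any tuple occurring in $Z(\beta,\mu)$, and let $W'$ be its span. If $x'$ is not a basis of $W'\cap T_h^*$, then this lattice has smaller determinant and the induction hypothesis applies to $W'$.

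Suppose instead that $x'$ is a basis. The orthogonal projection $\LL\to T_h^*$ is surjective with kernel $\Z v_h$. Since $x_i\equiv x_i'\pmod{T_h}$, there are $c_i\in\Q$ such that both $y_i=x_i+c_iv_h$ and $y_i'=x_i'+c_iv_h$ lie in $\LL$. The tuples $(v_h,y_1,\dots,y_t)$ and $(v_h,y_1',\dots,y_t')$ are bases of primitive sublattices of $\LL$, and they have the same Gram matrix. By Lemma \ref{lem:nikulin}(b), an element of $\Gamma_h$ carries $x$ to $x'$.

Thus $Z(\beta,\mu)$ is a positive multiple of $c(W)$ plus classes already known to lie in the span. This completes the induction.
\end{proof}

\begin{proposition}\label{prop:count}
For $p\ge5$ and $h<p$,
$$\#\mathcal F_h(\F_p)\ll p^{17}\Big(1+\frac{h^9}{p^{9/2}}\Big).$$
\end{proposition}

\begin{proof}
The Lefschetz trace formula, Deligne's bound on weights \cite{De} and Lemma \ref{lem:model}(a) give
$$\#\mathcal F_h(\F_p)\le\sum_jb_j(Y_h)\,p^{17-j/2}.$$
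By Lemma \ref{lem:low}, the terms with $j\le8$ contribute $\ll p^{17}\sum_{k\le4}(h/p)^k\ll p^{17}$. By Lemma \ref{lem:total}, the others contribute $\ll h^9p^{17-9/2}$.
\end{proof}

\section{A lower bound for the number of admissible isometries}

Throughout this section $2\le r\le16$ is fixed and $p$ is large.

\begin{proposition}\label{prop:lower}
There are $\gg_\epsilon p^{18-(r-1)/2-\epsilon}$ conjugacy classes of admissible $\gamma$ such that $\LL^\gamma$ has rank $r$ and
\begin{equation}\label{eq:trivialsha}
|\det\LL^\gamma|=p\prod_{\gamma_i\ne1}(1-\gamma_i),
\end{equation}
where the $\gamma_i$ are the eigenvalues of $\gamma$.
\end{proposition}

We build $\gamma$ from a trace form on a CM field, in the manner of Gross and McMullen \cite{GMc} and of Bayer-Fluckiger and Taelman \cite{BT}. We work with nonmaximal orders, so that no squarefree sieve is needed. Put
$$g=\Big\lfloor\frac{20-r}2\Big\rfloor\ge2,\qquad \nu=\begin{cases}2&\text{if $r$ is even,}\\1&\text{if $r$ is odd.}\end{cases}$$
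In both cases $g-1+1/\nu=(19-r)/2$. Fix a monic real polynomial $f_*$ of degree $g$ with $g$ simple roots in $(-2,2)$. Fix also a closed ball $\mathcal U$ of monic polynomials about $f_*$, all of which have this property.

\begin{lemma}\label{lem:polys}
There are $\gg p^{(19-r)/2}(\log p)^{-2}$ polynomials $f=py^g+a_1y^{g-1}+\dots+a_g\in\Z[y]$ such that:
\begin{enumerate}
\item[(i)] $f/p\in\mathcal U$, and $f$ is irreducible modulo $2$;
\item[(ii)] $f(2)=m$ and $f(-2)=(-1)^gs^\nu$, where $m,s,p$ are distinct odd primes;
\item[(iii)] $p\nmid a_1$ and $s\nmid f'(-2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $f_0\in\Z[y]$ with leading term $py^g$ which is irreducible modulo $2$. Then $f_0(\pm2)$ is odd. Let $\delta>0$ be small and fixed. Choose a prime $s$ with $s^\nu$ within $\delta p$ of $p|f_*(-2)|$. Then choose a prime $m$ within $\delta p$ of $pf_*(2)$, with
$$m\equiv(-1)^gs^\nu+f_0(2)-f_0(-2)\pmod 8.$$
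There are $\gg p^{1+1/\nu}(\log p)^{-2}$ such pairs with $m,s,p$ distinct.

By the congruence, we can satisfy (ii) by adding to $f_0$ a linear polynomial with even coefficients. We may further add $2(y^2-4)w(y)$ for any $w\in\Z[y]$ of degree at most $g-3$. If $\delta$ is small enough, $\gg p^{g-2}$ choices of $w$ give (i).

Suppose that $g\ge3$. The failure of (iii) fixes the top coefficient of $w$ modulo $p$, or fixes its constant coefficient modulo $s$ in terms of the others. This excludes $o(p^{g-2})$ choices. If $g=2$, then $4a_1=m-s^\nu$ and $4f'(-2)=m-s^\nu-16p$. For each $s$, condition (iii) then excludes only $O(p^{1/2})$ values of $m$.
\end{proof}

Fix such an $f$. By (i) we have $m\asymp s^\nu\asymp p$ and $\disc f\asymp p^{2g-2}$. The field $k=\Q[y]/(f)$ is totally real. Let $K=k(x)$, where $x+x^{-1}=y$. This is a CM field, with $\bar x=x^{-1}$. For $\alpha\in k^\times$, multiplication by $x$ is an isometry of the form
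$$b_\alpha(u,u')=\operatorname{Tr}_{K/\Q}(\alpha u\bar u').$$

We now define, for every prime $\ell$, orders $R_\ell^+\subset k\otimes\Q_\ell$ and $R_\ell\subset K\otimes\Q_\ell$, and an element $\alpha_\ell\in(k\otimes\Q_\ell)^\times$.

For $\ell\ne p$, put
$$R_\ell^+=\Z_\ell[y],\qquad R_\ell=R_\ell^+[x],\qquad\alpha_\ell=\varepsilon_\ell/f'(y),$$
where $\varepsilon_\ell$ is a unit of $R_\ell^+$, equal to $1$ unless $\ell\in\{m,s\}$. The trace dual of $R_\ell^+$ is $f'(y)^{-1}R_\ell^+$. Hence $(R_\ell,b_{\alpha_\ell})$ is even, and its dual is $(x-x^{-1})^{-1}R_\ell$. We have $R_\ell/(x\mp1)\cong\Z_\ell/(f(\pm2))$, so the lattice is unimodular unless $\ell\in\{m,s\}$. At $m$ its discriminant group has order $m$, and $x$ acts on it as $1$. At $s$ the group has order $s^\nu$, and $x$ acts as $-1$.

When $r$ is even we modify $R_s$. By (iii), $R_s^+$ has a factor $\Z_s$ on which $y+2$ has valuation $2$, and $y^2-4$ is a unit on the complementary factor. The corresponding factor of $R_s$ has index $s$ in an \'etale quadratic $\Z_s$-algebra, and we replace it by that algebra. This makes $(R_s,b_{\alpha_s})$ unimodular. When $r$ is odd we leave $R_s$ unchanged. We then choose $\varepsilon_s\in\Z_s^\times$ so that its discriminant form is opposite to the $s$-part of that of $\langle-2s\rangle$.

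At $p$, condition (iii) gives a factorization $f=(py-c)f_1$, with $c\in\Z_p^\times$ and $f_1\in\Z_p[y]$ monic. For $y=c/p$, the polynomial $x^2-yx+1$ has two roots in $\Q_p$, of valuations $\pm1$. Accordingly we put
$$R_p^+=\Z_p\times\Z_p[y]/(f_1),\qquad R_p=\Z_p^2\times\big(\Z_p[y]/(f_1)\big)[x],\qquad\alpha_p=\big(1,\ 1/f_1'(y)\big).$$
Since $p\nmid f(\pm2)$, the lattice $(R_p,b_{\alpha_p})$ is unimodular. Let $\tau_0$ be the real place of $k$ given by $y\mapsto\iota(c/p)$.

\begin{lemma}\label{lem:global}
For a suitable choice of $\varepsilon_m$, there is $\alpha\in k^\times$, positive at $\tau_0$ and negative at the other real places, with the following property. There are $\gg_\epsilon p^{(19-r)/2-\epsilon}$ lattices $T\subset K$, no two of which differ by multiplication by an element of $K^\times$, such that $(T\otimes\Z_\ell,b_\alpha)$ is $x$-equivariantly isometric to $(R_\ell,b_{\alpha_\ell})$ for all $\ell$.
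\end{lemma}

\begin{proof}
The $\alpha_\ell$ and the prescribed signs define an idele of $k$. Since $f(2)=m$, the factor of $f$ over $\Z_m$ belonging to the root $2$ modulo $m$ is Eisenstein in $y-2$. The corresponding factor of $R_m^+$ is therefore a discrete valuation ring with uniformizer $y-2$, and $K=k(\sqrt{y^2-4})$ is ramified at that place. So we can choose $\varepsilon_m$ in such a way that our idele lies in the kernel of the quadratic character of $K/k$.

By class field theory the idele then equals $\alpha(z\bar z)^{-1}$, for some $\alpha\in k^\times$ and some idele $z$ of $K$. The lattice $T$ with completions $z_\ell^{-1}R_\ell$ has the required local structure. So does $uT$, for every finite idele $u$ of $K$ with $u\bar u=1$.

Let $R\subset K$ and $R^+\subset k$ be the orders with completions $R_\ell$ and $R_\ell^+$. It remains to bound from below the image $I$ of the norm one ideles in $\Pic R$. Consider the norm map
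$$\Pic R=K^\times\backslash\mathbb A_{K,f}^\times/\widehat R^\times\longrightarrow \mathcal C:=k^\times_{>0}\backslash\mathbb A_{k,f}^\times/N(\widehat R^\times),$$
where $k^\times_{>0}$ denotes the totally positive elements. Its kernel is $I$, by Hasse's Norm Theorem. The ring $R$ is \'etale over $R^+$ except at one or two primes, where it is a tamely ramified extension of discrete valuation rings. So $N(\widehat R^\times)$ has index at most $4$ in the units of $\widehat R^+$. Thus $\#\mathcal C\ll\#\Pic R^+$, and
$$\#I\gg\#\Pic R/\#\Pic R^+.$$

For orders in fields of fixed degree, the Brauer--Siegel Theorem and the class number formula for orders give $\#\Pic\cdot\operatorname{Reg}=|\disc|^{1/2+o(1)}$. The regulators of $R$ and $R^+$ are comparable, since $u/\bar u$ is a root of unity for each unit $u$ of $R$. From the local definitions,
$$\disc R^+=\disc f,\qquad|\disc R|=(\disc f)^2\,|\det T|.$$
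Finally $|\det T|$ equals $m$ for even $r$ and $ms$ for odd $r$, so $|\det T|\asymp p^{2/\nu}$. We conclude that $\#I\gg_\epsilon p^{g-1+1/\nu-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Take $f$ and $T$ as in Lemmas \ref{lem:polys} and \ref{lem:global}, and let $\gamma$ act on $T\otimes\Q$ by $x$. The lattice $T$ is even, of signature $(2,2g-2)$. If $r$ is even, put $\widetilde T=T$. If $r$ is odd, adjoin an orthogonal vector $w$ with $w^2=-2s$ and $\gamma w=-w$. In that case let $\widetilde T$ be the overlattice of $T\oplus\Z w$ obtained by gluing the $s$-parts of the discriminant groups. This gluing is compatible with $\gamma$, which acts as $-1$ on both parts.

In either case $\widetilde T$ has signature $(2,18-r)$. Its discriminant group is cyclic, of order $m$ for even $r$ and $2m$ for odd $r$, and $\gamma$ acts trivially on it.

Choose a lattice $\Lambda$ without roots in the genus given by Lemma \ref{lem:nikulin}(a). Glue it to $\widetilde T$ to obtain $\LL$, and extend $\gamma$ by the identity on $\Lambda$. Then $\gamma$ preserves $\LL\otimes\Z_\ell$ for $\ell\ne p$. No gluing takes place at $p$, and the factor $\Z_p^2$ of $R_p$ supplies $L^{-1}$ and $L^1$. The corresponding real plane is positive definite because $\tau_0(\alpha)>0$.

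Since $x$ is not a root of unity, a vector $\rho\in\LL$ fixed by a power of $\gamma$ is orthogonal to $T$. For even $r$ it lies in $\Lambda$. For odd $r$ we have $\rho-\gamma\rho\in\Z w$, so either $\rho\in\Lambda$ or $\rho^2\le-s/2$. In no case is $\rho$ a root. Hence $\gamma$ is admissible, and $\LL^\gamma=\Lambda$.

The product of $1-\gamma_i$ over the conjugates of $x$ is $f(2)/p=m/p$. For odd $r$ the eigenvalue $-1$ contributes a further factor $2$. This proves \eqref{eq:trivialsha}.

The conjugacy class of $\gamma$ determines $f$, the isometry class of $\Lambda$, and the lattice $T$ up to multiplication by $K^\times$. By Lemmas \ref{lem:polys}, \ref{lem:global} and \ref{lem:mass}, the number of classes obtained is
$$\gg_\epsilon p^{\frac{19-r}2}\cdot p^{\frac{19-r}2}\cdot p^{\frac{r-1}2}\cdot p^{-\epsilon}=p^{18-\frac{r-1}2-\epsilon}.$$
\end{proof}

\section{Proof of the main results}

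\begin{proof}[Proof of Theorems \ref{thm:two} and \ref{thm:high}]
For $h\le Cp^{1/2}$ and large $p$, Proposition \ref{prop:count} gives $\#\mathcal F_h(\F_p)\ll p^{17}$. Proposition \ref{prop:reduction} then yields $P_r(p)\ll p^{-1+1/r}$ for every $r\ge2$.

For the lower bound, apply Lemma \ref{lem:taelman} to the isometries of Proposition \ref{prop:lower}. We obtain $\gg_\epsilon p^{18-(r-1)/2-\epsilon}$ pairwise nonisomorphic elliptic K3 surfaces. Their fibres are irreducible, so their generic fibres have rank exactly $r$. Comparing \eqref{eq:trivialsha} with \eqref{eq:AT} shows that their Brauer groups are trivial. Their automorphism groups are bounded, so by \eqref{eq:orbit} each accounts for $\gg p^4$ elements of $\mathcal E(p)$. Dividing by $\#\mathcal E(p)\sim p^{22}$ proves Theorem \ref{thm:high}. Theorem \ref{thm:two} is the case $r=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:average}]
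Let $\mathcal W\subset\mathbb A^{22}$ be the open subscheme over $\Z[\frac16]$ on which the Weierstrass surface is smooth. It contains all but a proportion $O(1/p)$ of $\mathcal E(p)$. On $\mathcal W$, the complement of $U$ in $H^2(\,\cdot\,,\Q_2(1))$ is an orthogonal local system of rank $20$. The rank $r(E)$ is the multiplicity of the eigenvalue $1$ of Frobenius on it, so the determinant of Frobenius is $(-1)^{r(E)}$.

The determinant defines an \'etale double cover of $\mathcal W$. Over $\C$ this cover is connected, since the monodromy contains Picard--Lefschetz reflections (see \cite{dJF}). It is therefore geometrically irreducible modulo every large $p$. By the Lang--Weil estimate, each parity of $r(E)$ occurs for a proportion $\frac12+O(p^{-1/2})$ of the family.

The three estimates now follow from the upper bound in Theorem \ref{thm:two} and the inequality $r(E)\le20$. The proportions of rank $0$ and rank $1$ add up to $1-P_2(p)$, so the lower bound in Theorem \ref{thm:two} gives the assertion on the exponent.
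\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LT}]
For $p\le H$, each residue class modulo $p$ contains a proportion $\asymp p^{-22}$ of the pairs $(A,B)$. The average in question is therefore $\asymp\sum_{5\le p\le x}P_2(p)$. We conclude by Theorem \ref{thm:two} and the Prime Number Theorem.
\end{proof}

\end{document}
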